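\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\N}{\mathbb N}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\X}{\mathcal X}
\newcommand{\Xor}{\mathcal X_{\rm or}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\CKh}{\operatorname{CKh}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}

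\title[Functoriality of the Khovanov homotopy type]{Functoriality of the Khovanov homotopy type in $\R^3$ and its failure in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Krushkal--Wedrich spectrum is a stable homotopy refinement of Blanchet's oriented model of Khovanov homology. We show that it is functorial, with no sign ambiguity, for link cobordisms in $\R^3\times[0,1]$. We then show that, unlike Khovanov homology, neither this spectrum nor that of Lipshitz--Sarkar is functorial in $S^3\times[0,1]$, even up to sign. The obstruction is detected by a functional Steenrod square, which we identify with Turner's differential for every link.
\end{abstract}

\maketitle

\section{Introduction}

A link cobordism $C\colon L\to L'$ in $\R^3\times I$, where $I=[0,1]$, induces a map of Khovanov homology groups \cite{Kho00}. Up to sign, this map depends only on the isotopy class of $C$ \cite{Jac04,Bar05}. Applications to $4$-manifolds need two improvements of this statement. The first is the removal of the sign, for which there are several methods \cite{Cap08,CMW09,Bla10,San20}. The second is invariance under isotopies in $S^3\times I$. This comes down to one additional, non-local movie move, the \emph{sweep-around move}, and was proved by Morrison--Walker--Wedrich \cite{MWW22}.

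Both questions can be asked about the spectrum $\X(L)=\bigvee_j\X^j(L)$ of Lipshitz and Sarkar \cite{LS14a}, whose cohomology is $\Kh(L)$, and about its cobordism maps $\X(C)$ from \cite{LS14b}. Krushkal and Wedrich \cite[Theorem 1.1]{KW21} constructed a link invariant $\Xor(L)\simeq\X(L)$ refining Blanchet's theory. Their stated goals were a fully functorial stable homotopy invariant and, eventually, a refinement of the $4$-manifold invariants of \cite{MWW22}. They left the isotopy invariance of cobordism maps open. The strongest result we know of is due to Lawson--Lipshitz--Sarkar \cite{LLS22}: the map $\X(C)$ is invariant \emph{up to sign} under isotopies \emph{in $\R^3\times I$}.

In this paper we answer both questions. The first answer is the expected one.

\begin{theorem}\label{thm:R3}
The invariant $\Xor$ extends to a contravariant functor from the category of oriented links in $\R^3$ and isotopy classes of oriented cobordisms in $\R^3\times I$ to the stable homotopy category. The map $\Xor(C)$ agrees with $\X(C)$ up to sign, and it induces Blanchet's map on cohomology.
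\end{theorem}

The second answer is negative, and a planar isotopy already gives a counterexample.

\begin{theorem}\label{thm:trefoil}
Let $K$ be the trefoil, drawn as the closure of the braid $(\sigma_1\sigma_2)^2$, and let $\rho\colon K\to K$ be the trace of the rotation of this diagram by $\pi$. Then $\rho$ is isotopic rel boundary in $S^3\times I$ to the product cobordism. However,
\[
\X(\rho)=\id\ \text{ on }\ \X^1(K)\simeq S^0,\qquad
\X(\rho)=-\id\neq\id\ \text{ on }\ \X^7(K)\simeq\Sigma\RP^2 .
\]
\end{theorem}

Hence no change of overall signs, and no change of the maps assigned to Reidemeister and Morse moves, can make $\X$ or $\Xor$ functorial in $S^3\times I$.

Our third result identifies the obstruction for all links. Let $S_L\colon L\to L$ be the union of $L\times I$ with a round sphere in $\R^3\times\{\frac12\}$ enclosing $L$. In $S^3\times I$ the sphere can be shrunk through the point at infinity, and the resulting cobordism induces the zero map of spectra. Let
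\[
\beta\colon \Kh^{i,j}(L;\F)\longrightarrow\Kh^{i+1,j+2}(L;\F)
\]
be Turner's differential \cite{Tur06}, the first differential of the Bar-Natan spectral sequence.

\begin{theorem}\label{thm:turner}
For every link $L$, the map $\X(S_L)\colon\X^{j+2}(L)\to\X^j(L)$ vanishes on cohomology, and its functional Steenrod square is Turner's differential:
\[
\Sq^2_{\X(S_L)}(y)\equiv\beta(y)\pmod{\operatorname{im}\Sq^2}
\qquad\text{for all } y\in\ker\Sq^2\subset\Kh(L;\F).
\]
\end{theorem}

\begin{corollary}\label{cor:alt}
If $L$ is a nontrivial alternating knot, then $\X(S_L)$ is not null-homotopic, and the sweep-around move does not induce $\pm\id$ on $\X(L)$.
\end{corollary}

In particular, the maps of spectra distinguish cobordisms in $\R^3\times I$ that Khovanov homology does not. It also follows that the construction of \cite{MWW22} cannot be applied to $\X$ as it stands. Isotopy invariance of the maps $\X(C)$ for links in $S^3$ is asserted in \cite[Section 3]{KNO26}, where it is used to define a lasagna homotopy type; Theorem~\ref{thm:trefoil} is a counterexample to that assertion. The closest precedent is the result of Migdail--Wehrli \cite{MW24} that the sweep-around move acts nontrivially on \emph{odd} Khovanov homology. There the failure is visible on homology groups.

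The proofs use three tools:
\begin{itemize}
\item the spectral tangle invariants of \cite{LLS22}, with their gluing and duality theorems;
\item the detection of signs in Lee's deformation, an idea taken from Blanchet \cite{Bla10} and Sano \cite{San20};
\item the group action on the spectrum of a periodic diagram, studied by Borodzik--Politarczyk--Silvero \cite{BPS21} and Stoffregen--Zhang \cite{SZ24}.
\end{itemize}
Theorem~\ref{thm:R3} follows quickly from the first two, see Section~\ref{sec:signs}. Theorem~\ref{thm:trefoil} is proved by hand in Section~\ref{sec:trefoil}, using only the third. In Section~\ref{sec:sphere} we prove Theorem~\ref{thm:turner} up to a universal constant in $\F$, and then evaluate the constant on the trefoil. The idea of studying cobordism maps through Hopf-type invariants appears in the last section of \cite{LLS22}.

The obstruction found here is a multiple of the Hopf map $\eta$. We do not decide whether functoriality in $S^3\times I$ holds after inverting $2$, or after smashing with a ring spectrum in which $\eta=0$. We also do not address higher coherence of the functor in Theorem~\ref{thm:R3}.

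\section{Khovanov spectra of links and tangles}\label{sec:background}

This section collects the results that we use. Diagrams of spectra and group actions are understood to be homotopy coherent, that is, as functors of $\infty$-categories. Equalities of maps are equalities of homotopy classes. We mostly suppress grading shifts.

\subsection{The spectrum of a link diagram}\label{sec:spectrum}
Let $D$ be an oriented link diagram. For a set $u$ of crossings, $D_u$ is the resolution with $1$-smoothings exactly at $u$. A \emph{generator} over $u$ is a labelling of the circles of $D_u$ by $1$ and $x$. Its quantum degree is $n_+-2n_-+|u|+\#1-\#x$, and we call $\#x$ its \emph{weight}.

The generators, the nonzero entries of the Khovanov differential and the ladybug matchings define a functor from the cube to the Burnside category. This gives a cube of spectra, with one sphere for each generator, and $\X(D)$ is its total cofibre, desuspended $n_-$ times \cite{LLS20}. A generator over $u$ contributes the cell $\Sigma^{-n_-}S^{\R^u}$. A set of generators closed under the Khovanov differential spans a quotient spectrum, and its complement spans a subspectrum. The construction is natural for isomorphisms of the pair consisting of the set of crossings and the Burnside functor. A planar isotopy gives such an isomorphism, and this is how it acts on $\X$.

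The paper \cite{LLS22} uses a covariant version, which we denote by $\Y(D)$. Its cellular \emph{chain} complex is the Khovanov complex of $D$. Exchanging the labels $1$ and $x$ identifies $\X(D)$ with $\Y$ of the mirror diagram, and the map of a movie with the map of the reversed mirror movie. On complexes this operation is transposition. We use it to pass between $\X$ and $\Y$. Nothing below depends on which of the two ladybug conventions is chosen.

\subsection{Tangles}
A \emph{diskular tangle} is a tangle diagram in a disk with holes, with an even number of endpoints on each boundary circle. It has an invariant $\Y(T)$, which is a graded multi-module over the spectral arc algebras of the boundary circles. Orientations affect only grading shifts. The module of a single crossing is the cofibre of the saddle map between the modules of its resolutions.

\begin{theorem}[{\cite[Sections 4--7]{LLS22}}]\label{thm:LLS}
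The following statements hold, and on chains they recover the corresponding statements about Khovanov's tangle invariants.
\begin{enumerate}
\item[(a)] Inserting a tangle into a hole corresponds to the derived tensor product over the arc algebra of that hole. The gluing equivalences are associative up to homotopy.
\item[(b)] Movies induce maps of multi-modules, obtained by gluing local maps to identity maps. Movies of isotopic cobordisms induce the same map up to sign.
\item[(c)] Let $T,T'$ be tangles in a disk with the same endpoints. Up to a shift, the spectrum of module maps $\Y(T)\to\Y(T')$ is $\Y(\widehat T\cup T')$, where $\widehat T$ is the reflection of $T$ in the boundary of the disk.
\item[(d)] Dotted cobordisms, where a dot acts by multiplication by $x$, induce maps well defined up to sign. If $C'$ is obtained from $C$ by attaching a tube, then $\Y(C')=\pm\Y(C_1)\pm\Y(C_2)$, where $C_1$ and $C_2$ are copies of $C$ with a dot at one or the other foot of the tube.
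\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:rigid}
Suppose that $\widehat T\cup T'$ is an unlink. By (c), the mapping spectrum is a wedge of $0$-spheres, indexed by the square-free monomials in the dots on its components. So maps $\Y(T)\to\Y(T')$ are determined by their chain homotopy classes, and $\pi_1$ of the mapping spectrum is $\eta\cdot\pi_0\cong\pi_0/2$. In particular, a grading-preserving equivalence between the two sides of a Reidemeister move is unique up to sign. Likewise, the dots on the two ends of one strand of a crossing are negatives of each other, as they are on chains.
\end{remark}

\subsection{Comparison with Blanchet's model}\label{sec:blanchet}
Let $\CKh_t$ be the Khovanov complex for the Frobenius algebra $\Z[t][x]/(x^2-t)$, with Bar-Natan's cobordism maps \cite{Bar05}. We choose the signs of the local maps so that $t=0$ recovers the maps induced by those of the spectra. Statements (a)--(c) also hold for $\CKh_t$, see \cite{Bar05,CMW09}. Setting $t=1$ over $\Q$ gives Lee homology. An oriented link cobordism without closed components induces a nonzero map on Lee homology \cite{Ras05}, \cite[Section 3.3]{San20}.

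Blanchet's foam theory, deformed in the same way, is functorial with no sign ambiguity \cite{Bla10,ETW18,BHPW23}. Its complex is isomorphic to $\CKh_t(D)$ by an isomorphism $\Phi_D$ which intertwines the maps of elementary movies up to sign \cite[Section 4]{BHPW23}. We write $\sg(e)\in\{\pm1\}$ for this sign, so that the foam map of an elementary movie $e$ corresponds to $\sg(e)\CKh_t(e)$. We extend $\sg$ multiplicatively to movies. Finally, \cite[Lemma 4.6 and Proposition 4.7]{KW21} give an equivalence $\Xor(D)\simeq\X(D)$ realizing $\Phi_D$ at $t=0$. We use it to identify the two spectra.

\section{Signs of cobordism maps}\label{sec:signs}

The goal of this section is to prove Theorem~\ref{thm:R3}. An essential map of spectra can vanish on cohomology, so the signs in Theorem~\ref{thm:LLS}(b) cannot simply be read off from the homology of links. We compare them locally instead.

By Carter--Saito \cite{CS93}, movies of isotopic cobordisms are connected by movie moves, exchanges of distant elementary movies, and relations expressing naturality under planar isotopy. We call all of these \emph{elementary relations}.

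\begin{lemma}\label{lem:samesign}
Let $M,M'$ be the two sides of an elementary relation between movies of oriented links. There is a single sign $\epsilon$ such that $\X(M)=\epsilon\X(M')$ and $\CKh_t(M)\simeq\epsilon\CKh_t(M')$.
\end{lemma}

\begin{proof}
By transposition it suffices to treat $\Y$. The two theories are natural under planar isotopy in the same way, by construction. Every other relation is supported in a disk. For an exchange of distant movies, take the union of their two disks with a thin band transverse to the diagram. Let $m,m'\colon T\to T'$ be the restrictions of $M,M'$ to this disk. There are signs with
\[
\Y(m)=\epsilon\,\Y(m'),\qquad \CKh_t(m)\simeq\epsilon'\CKh_t(m'),
\]
and gluing gives the same identities for $M,M'$. Both identities specialize to $\CKh_0$. So $\epsilon=\epsilon'$, provided that the homotopy class of $\CKh_0(m')$ has infinite order.

In every case, the surface of $m'$ is a split union of $r$ trivial disks, for some $r$, and its boundary $\widehat T\cup T'$ is an $r$-component unlink. By duality, homotopy classes of maps $\CKh_t(T)\to\CKh_t(T')$ form the module $\Z[t][x_1,\dots,x_r]/(x_i^2-t)$. The class of $m'$ has the degree of the element $1$, so it is an integer. This integer is nonzero, because $M'$ has no closed components and hence is nonzero on Lee homology. It remains nonzero at $t=0$.
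\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:R3}]
For a movie $M$ put $\Xor(M)=\sg(M)\X(M)$. This respects composition and induces Blanchet's map on cohomology. Let $M,M',\epsilon$ be as in Lemma~\ref{lem:samesign}. Functoriality of the deformed foam theory gives
\[
\sg(M')\CKh_t(M')\simeq\sg(M)\CKh_t(M)\simeq\epsilon\sg(M)\CKh_t(M').
\]
Since $M'$ is nonzero on rational Lee homology, $\sg(M')=\epsilon\sg(M)$. Therefore $\Xor(M)=\Xor(M')$.
\end{proof}

\section{A symmetry of the trefoil}\label{sec:trefoil}

Here we prove Theorem~\ref{thm:trefoil}. We treat the isotopy first and the map of spectra second.

\subsection{The isotopy}
\begin{lemma}\label{lem:isotopy}
The cobordism $\rho$ is isotopic rel boundary in $S^3\times I$ to $K\times I$.
\end{lemma}

\begin{proof}
Write $K=\{(e^{3i\theta},e^{2i\theta})/\sqrt2\}\subset S^3\subset\mathbb C^2$ and $\infty=(0,1)$. The braid axis is the circle where the first coordinate vanishes. The torus $S^1\times S^1$ acts on $S^3$, and $\rho$ is the trace of the loop of oriented knots $\ell(t)=(e^{\pi it},1)\cdot K$, $t\in I$. The elements $(e^{3i\theta},e^{2i\theta})$ preserve $K$, so also $\ell(t)=(1,e^{-2\pi it/3})\cdot K$. Thus $\ell^2$ is given by a full rotation in the first coordinate, and $\ell^3$ by a full rotation in the second. Both rotations represent the generator of $\pi_1SO(4)=\Z/2$. Hence $\ell^2=\ell^3$ in the fundamental group of the space of oriented knots in $S^3$, and $\ell$ is null-homotopic. The traces of the loops in a null-homotopy form the required isotopy.
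\end{proof}

\subsection{The action on the spectrum}
Number the crossings $1,2,3,4$ in the order of the braid word. The rotation permutes them by $\tau=(13)(24)$. It preserves the orientation of the plane, hence the ladybug matchings, and so it is an involution of the Burnside functor. This gives an action of the group $C_2$ on each $\X^j(K)$, with generator $\X(\rho)$. Let $\alpha$ be the real sign representation of $C_2$. Let $C_2$ act on $\RP^2$ by $[y_0:y_1:y_2]\mapsto[-y_0:y_1:y_2]$, with base point $[0:0:1]$.

\begin{proposition}\label{prop:moore}
As a spectrum with $C_2$-action, $\X^7(K)$ is equivalent to $S^\alpha\wedge\RP^2$.
\end{proposition}

\begin{proof}
We have $n_+=4$ and $n_-=0$, so the generators in quantum degree $7$ satisfy $|u|+\#1-\#x=3$. They are as follows.
\begin{itemize}
\item Over $\emptyset$, over a single crossing, and over $12$, $23$, $34$, $14$ there are three, two and one circles respectively. In each case the only generator $[u]$ has all labels $1$.
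\item Over $13$ there is a circle $c_0$ around the axis and two further circles $c_2,c_4$, where $c_i$ is adjacent to the crossing $i$. Similarly, over $24$ there are circles $c_0,c_1,c_3$. Over the triple omitting $i$ there are two circles: a circle $c_0$ around the axis, and $c_i$. In all these cases exactly one circle is labelled $x$. We write $[u;i]$ for the generator with $x$ on $c_i$.
\item Over $1234$ there is one circle, and the generator $[1234]$ labels it $x$.
\end{itemize}
Up to signs, the differential is given by
\begin{align*}
[\emptyset]&\mapsto[1]+[2]+[3]+[4], &
[1]&\mapsto[12]+[14]+[13;2]+[13;4],\\
[13;0]&\mapsto[123;0]+[134;0], &
[12]&\mapsto[123;0]+[123;4]+[124;0]+[124;3],\\
[13;2]&\mapsto[123;0]+[134;2], &
[123;0]&\mapsto[1234],\qquad [123;4]\mapsto[1234],
\end{align*}
together with the formulas obtained by permuting $1,2,3,4$ cyclically.

The set $\{[13;0],[123;0],[134;0],[1234]\}$ is $\tau$-invariant, closed under the differential and acyclic. Once it is deleted, the same is true of $\{[13;2],[134;2],[13;4],[123;4]\}$. Deleting both sets leaves an invariant subspectrum $W$ whose inclusion in $\X^7(K)$ is an equivalence.

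Let $W_0\subset W$ be the subspectrum spanned by the nine generators in the first item above and by $[24;0]$. No differential connects $[24;0]$ to the other nine, so $W_0$ is a wedge of two invariant pieces. The generator $[24;0]$ gives the sphere of the permutation representation on $\{2,4\}$, which is $S^{1+\alpha}$. The other nine generators are indexed by the faces $u$ of the $4$-cycle $1,2,3,4$, including the empty face, and all correspondences between them have one element. Their realization is therefore the one-point compactification of $\bigcup_u[0,\infty)^u$, the open cone on the $4$-cycle. Since $\tau$ acts on this cone by a half turn,
\[
W_0\simeq S^{2\alpha}\vee S^{1+\alpha}.
\]

The quotient $W/W_0$ is the wedge of the two spectra spanned by
\[
\{[24;1],[124;0],[234;1]\}\qquad\text{and}\qquad\{[24;3],[234;0],[124;3]\}.
\]
They are exchanged by $\tau$, and each is equivalent to $S^3$. So $W$ is the cofibre of an equivariant map
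\begin{equation}\label{eq:attach}
(C_2)_+\wedge S^2\longrightarrow S^{2\alpha}\vee S^{1+\alpha}.
\end{equation}
By adjunction, such a map is determined by a non-equivariant map $S^2\to S^2\vee S^2$, that is, by two degrees. The fundamental cycle of the first $S^3$ is $[124;0]\pm[234;1]$. Its cellular boundary in $W$ is $\pm[12]\pm[14]\pm[23]\pm[34]\pm[24;0]$. Hence both degrees are $\pm1$. Their signs do not affect the cofibre, since $-\id$ is an equivariant automorphism of each summand.

Now consider the lines $\{y_1=0\}$ and $\{y_0=0\}$ in $\RP^2$. Their union is $S^\alpha\vee S^1$. Its complement consists of two open disks, which are exchanged by the involution, and each is attached with degree $\pm1$ on each line. Thus $S^\alpha\wedge\RP^2$ is also the cofibre of \eqref{eq:attach}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trefoil}]
The first claim is Lemma~\ref{lem:isotopy}. In quantum degree $1$ the only generator is $x\otimes x\otimes x$ over $\emptyset$, so $\X^1(K)=S^0$ with the trivial action.

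The involution of $\RP^2$ is induced by $\operatorname{diag}(1,-1,-1)\in SO(3)$. So it is freely homotopic to the identity, and its suspension is homotopic to the identity. The involution of $S^\alpha$ has degree $-1$. By Proposition~\ref{prop:moore}, $\X(\rho)=-\id$ on $\X^7(K)$. Finally, $2\cdot\id\ne0$ on the mod $2$ Moore spectrum $M$. Indeed, the cone of this map is $M\wedge M$, on which $\Sq^2$ is nonzero by the Cartan formula.
\end{proof}

\begin{remark}
Since $\widetilde{KO}(\RP^2)=\Z/4$, the groups $KO^*(\X(L))$ already fail to be functorial in $S^3\times I$.
\end{remark}

\section{The enclosing sphere}\label{sec:sphere}

In this section we prove Theorem~\ref{thm:turner} and Corollary~\ref{cor:alt}. Turner's differential is induced by a chain map $\beta$ over $\F$. It is defined like the Khovanov differential $d$, from the merge $x\otimes x\mapsto x$ and the split $1\mapsto1\otimes1$, with all other values zero. Equivalently, $d+h\beta$ is the differential for the Frobenius algebra with
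\begin{equation}\label{eq:BN}
x^2=hx,\qquad \Delta(1)=x\otimes1+1\otimes x+h\,1\otimes1 .
\end{equation}
The transpose of $\beta$ is Turner's map for the mirror diagram, so we may work with $\Y$.

Fix a diagram $D$. Let $S_D^k$ be the cobordism $S_D$ with $k$ dots on the sphere, and put
\[
b=\Y(S^0_D),\qquad a=\Y(S^1_D).
\]
We use the following movie. A circle is born next to $D$ and receives $k$ dots. An arc $\gamma$ of this circle passes over all of $D$, and then returns under all of $D$. Finally the circle dies. The maps $a$ and $b$ control the difference between $\R^3$ and $S^3$.

\begin{lemma}\label{lem:tube}
Let $C,C'\subset\R^3\times I$ be cobordisms starting at $D$ which are isotopic rel boundary in $S^3\times I$. Then there are cobordisms $C=C_0,C_1,\dots,C_r=C'$ with the same boundary such that, for each $i$, either $\Y(C_{i+1})=\pm\Y(C_i)$ or
\[
\Y(C_{i+1})=\pm\Y(C_i)\circ a\pm\Y(C_i^\bullet)\circ b .
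\]
Here $C_i^\bullet$ is $C_i$ with one dot.
\end{lemma}

\begin{proof}
A generic isotopy crosses the arc $\{\infty\}\times I$ finitely many times, transversally. Each crossing changes the surface by tubing it to a small linking sphere of this arc. In $\R^3\times I$, the linking sphere is a large round sphere in a time slice. Cut the tube using Theorem~\ref{thm:LLS}(d), and slide the sphere to the beginning of the cobordism.
\end{proof}

\subsection{A first-order deformation of the cube}\label{sec:deform}
We lift $a$ and $b$ to endomorphisms of the cube of resolutions that commute coherently with dots.

Choose a set $P$ of marked points, one on each edge of $D$. A component without crossings counts as an edge. Remove small disks around the $n$ crossings and around the marked points, leaving a crossingless diskular tangle $Q$. In the hole of a crossing place the saddle map, viewed as a diagram of modules indexed by the category $[1]=(0\to1)$. In the hole of a marked point place the module of an arc with its endomorphism $x$, viewed as a diagram indexed by the one-object category $B\N$. Tensoring with $\Y(Q)$ gives a diagram of spectra
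\[
G\colon[1]^n\times(B\N)^P\longrightarrow\mathrm{Sp}.
\]
Its value at a vertex $u$ is $\Y(D_u)$. The generating morphisms act by the saddle maps $s$ and the dots $x_p$, $p\in P$. The total cofibre in the cube directions is $\Y(D)$.

Arrange the movie of $S_D^k$ so that $\gamma$ passes the holes one at a time. Each frame in which $\gamma$ avoids the holes defines a diagram of spectra in the same way. We assign a natural transformation to each step. A step supported away from the holes gives a map of multi-modules, and hence a natural transformation.

It remains to treat a jump of $\gamma$ across one hole. Let $T_-$ and $T_+$ be the annular tangles around this hole before and after the jump. They consist of radial strands and the arc $\gamma$. By Theorem~\ref{thm:LLS}(a), it suffices to give an equivalence between the two diagrams of modules obtained by tensoring the contents of the hole with $\Y(T_-)$ and with $\Y(T_+)$. Both $[1]$ and $B\N$ are free on one arrow. So we need an equivalence for each object and one homotopy, with no further coherence. On objects we take the maps of the evident isotopies.
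\begin{itemize}
\item At a crossing, the square formed with the saddle maps commutes up to sign by Theorem~\ref{thm:LLS}(b). We absorb the sign in one of the two equivalences and choose a homotopy. By Remark~\ref{rem:rigid}, the induced equivalence of cofibres is the Reidemeister III map up to sign.
\item At a marked point, the dot changes sign when it slides through the crossing with $\gamma$, again by Remark~\ref{rem:rigid}. So we replace $x$ by $-x$ in this hole at the first jump, and restore it at the second. We choose the two local homotopies once and for all, independently of $D$, $p$ and $k$.
\end{itemize}
All choices are made homogeneous for the quantum grading. The composite of all steps is a natural endomorphism $F^k$ of $G$. It induces $\pm\Y(S_D^k)$ on the total cofibre and $\pm\Y(S^k_{D_u})$ at the vertex $u$.

The spectra $\Y(D_u)$ are wedges of $0$-spheres, so maps between them are determined by homology. On homology the sphere can be shrunk through infinity \cite{MWW22}. Therefore
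\begin{equation}\label{eq:flat}
\Y(S^0_{D_u})=0,\qquad\Y(S^1_{D_u})=\pm\id,\qquad\Y(S^2_{D_u})=0 .
\end{equation}
The sign of $F^1$ at $u$ is independent of $u$, because $F^1$ commutes with the saddle maps and these have infinite order. We normalize the overall signs so that $F^1$ is the identity at every vertex, and so that $F^0$ and $F^1$ induce $b$ and $a$.

From now on let $k\in\{0,1\}$. Put $N=F^0$ if $k=0$ and $N=F^1-\id$ if $k=1$, and choose a null-homotopy of $N_u$ for every $u$. Let
\[
V_u=H_0(\Y(D_u);\F)=\F[x_1,\dots,x_m]/(x_i^2),
\]
with one variable for each circle of $D_u$. For a morphism $g\colon u\to v$ of the index category, the naturality homotopy $N_v\,G(g)\simeq G(g)\,N_u$ and the chosen null-homotopies form a loop
\[
\delta(g)\in\pi_1\Map(\Y(D_u),\Y(D_v))=\eta\cdot\Hom(V_u,V_v).
\]
We regard $\delta(g)$ as a linear map, and we also write $g$ for the map $V_u\to V_v$ induced by $G(g)$. Pasting naturality squares gives $\delta(g'g)=\delta(g')g+g'\delta(g)$. Thus
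\[
\hat g=g+h\,\delta(g)
\]
defines a functor from $[1]^n\times(B\N)^P$ to modules over $\Lambda=\F[h]/(h^2)$, with values $V_u\otimes\Lambda$. In particular, the operators $\hat x_p$ commute with each other and with the deformed saddles $\hat s$. All these maps are homogeneous if $h$ is given weight $1-k$. Let $\delta$ be the sum of the maps $\delta(s)$ over the edges of the cube. Then $d+h\delta$ is a differential, so $\delta$ is a chain map.

We next relate $\delta$ to the functional square. Let $f\colon E\to E'$ be a map of spectra that vanishes on mod $2$ cohomology, and let $y\in H^m(E';\F)$ satisfy $\Sq^2y=0$. Extending $y$ over the cone of $f$ and applying $\Sq^2$ gives Steenrod's class
\[
\Sq^2_f(y)\in H^{m+1}(E;\F)/\operatorname{im}\Sq^2 .
\]
Equivalently, lift $y$ to the fibre $\Pi$ of $\Sq^2\colon\Sigma^mH\F\to\Sigma^{m+2}H\F$, compose with $f$, and lift the result to $\Sigma^{m+1}H\F$. This operation is natural, and it is additive in $f$.

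\begin{lemma}\label{lem:functional}
Let $f=b$ if $k=0$ and $f=a-\id$ if $k=1$. Then $f$ vanishes on cohomology with any coefficients, and $\Sq^2_f(y)$ is represented by $y\circ\delta$.
\end{lemma}

\begin{proof}
The filtration of $\Y=\Y(D)$ by height in the cube is its filtration by skeleta $\Y^{(m)}$. The map $f$ is induced by $N$, so it is filtered, and we have chosen null-homotopies of it on the subquotients. These deform $f$ to a map taking $\Y^{(m+1)}$ to $\Y^{(m)}$ for all $m$. This proves the first claim. The resulting map $\Y^{(m+1)}/\Y^{(m)}\to\Y^{(m)}/\Y^{(m-1)}$ involves only two adjacent layers of the cube. It is given by the edge homotopies, closed up by the null-homotopies at the vertices, so it is $\eta\delta$.

A lift $\Y\to\Pi$ of $y$ factors through $\Y/\Y^{(m-1)}$. Its composite with $f$ then factors through $\Y/\Y^{(m)}$. On an $(m+1)$-cell $e$, this composite is $y(\delta e)\,\eta$ times the generator of $\pi_m\Pi$. The claim follows because $\eta\colon\pi_m\Pi\to\pi_{m+1}\Pi$ is an isomorphism.
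\end{proof}

\subsection{The square of a dot}
We have not required $F^k$ to respect the relation $x^2=0$. The next lemma measures its failure to do so.

\begin{lemma}\label{lem:square}
There is a constant $c\in\F$, independent of $D$, $u$ and $p$, such that $\hat x_p^2=ch\,x_p$ if $k=0$. If $k=1$, then $\hat x_p^2=0$.
\end{lemma}

\begin{proof}
We have $\hat x_p^2=h\,\delta(x_p^2)$. The space of weight two endomorphisms of the module of an arc is contractible, so $(\pm x)^2$ has a canonical null-homotopy. It induces a null-homotopy of $x_p^2$ in every frame of the movie.

Fix $u$, and let $\varphi\colon E\to E'$ be the value at $u$ of a step or of a composite of steps. The naturality homotopy $\varphi x_p^2\simeq x_p^2\varphi$, closed up by the null-homotopies of $x_p^2$, is a loop $\omega(\varphi)\in\pi_1\Map(E,E')$. Pasting squares gives
\[
\omega(\varphi'\varphi)=\omega(\varphi')\varphi+\varphi'\omega(\varphi).
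\]
If two composable maps are both given null-homotopies, then the two resulting null-homotopies of their composite are homotopic. Applying this to $N_u$ and $x_p^2$, and using $\omega(\id)=0$, we get $\delta(x_p^2)=\omega(N_u)=\omega(F^k_u)$.

Every step other than the two jumps across $p$ is a natural transformation of exact functors of the module placed in the hole at $p$. Such a step is compatible with the null-homotopy of $x^2$, and so it has $\omega=0$.

For a jump across $p$, the loop $\omega$ is induced from a weight two class in $\pi_1$ of the endomorphism spectrum of a one-crossing tangle. By Remark~\ref{rem:rigid}, this spectrum is a wedge of spheres indexed by $1$, $x_p$, $x_\gamma$ and $x_px_\gamma$, where $x_\gamma$ is a dot on $\gamma$. So the classes for the two jumps are $c_1\,\eta\,x_px_\gamma$ and $c_2\,\eta\,x_px_\gamma$. The constants $c_1,c_2\in\F$ depend only on the two fixed local homotopies.

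Put $c=c_1+c_2$. Then $\delta(x_p^2)$ is $c$ times the mod $2$ homology map of $S^k_{D_u}$ with one extra dot at $p$ and one extra dot on the sphere. By \eqref{eq:flat}, this map is $x_p$ if $k=0$ and zero if $k=1$.
\end{proof}

\subsection{Identification of the deformation}
The commutation relations and Lemma~\ref{lem:square} determine as much of $\delta$ as we need. Recall that reduced Khovanov homology is \emph{thin} if it is supported on one diagonal $j-2i=\mathrm{const}$.

\begin{proposition}\label{prop:identify}
If $k=0$, then $\delta$ is chain homotopic to $c\beta$. If $k=1$ and the reduced Khovanov homology of $D$ over $\F$ is thin, then $\delta$ induces zero on homology.
\end{proposition}

\begin{proof}
Let $R_u$ be the commutative $\Lambda$-algebra of operators on $V_u\otimes\Lambda$ generated by the $\hat x_p$. Since $h$ is nilpotent, the element $\one=1\otimes\dots\otimes1$ generates $V_u\otimes\Lambda$ over $R_u$. A faithful cyclic module over a commutative ring is free. So $r\mapsto r\one$ identifies $R_u$ with $V_u\otimes\Lambda$, and $R_u/h=V_u$.

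\emph{Step 1: normalizing the dots.} Suppose that $p,p'$ lie on the same circle of $D_u$. Then $\hat x_p+\hat x_{p'}=hy_u$ in $R_u$, for a unique $y_u\in V_u$ of weight $k$. Let $e_u(p,p')\in\F$ be the sum of the coefficients of $y_u$.

We use the following observation. Let $s\colon u\to v$ be an edge of the cube. Suppose that a sum of operators $\hat x_p$ equals $hy_u$ in $R_u$ and $hy_v$ in $R_v$. Then $y_u$ and $y_v$ have the same coefficient sum. Indeed, commutation with $\hat s$ gives $s(y_u)=y_v\,s(\one)$. For a merge, this says that $y_v$ is obtained from $y_u$ by identifying two variables. For a split into circles $1$ and $2$, it says that $(\tilde y_u+y_v)(x_1+x_2)=0$, where $\tilde y_u$ is obtained from $y_u$ by renaming the variable of the split circle $x_1$. Since $k\le1$, the element $\tilde y_u+y_v$ is then $0$ or $x_1+x_2$.

Let $\Gamma$ be the planar graph with vertex set $P$ and one edge for each corner of each crossing. A corner is an arc of $D_u$ for all $u$ in a facet of the cube. By the observation, its value under $e_u$ is constant on that facet. This defines a $1$-cochain $e$ on $\Gamma$. The cycles of $\Gamma$ are generated by the boundary components of the regions of $D$ and by the $4$-cycles around the crossings. A cycle of the first kind is a circle in one of the two checkerboard resolutions, so $e$ vanishes on it. On a cycle of the second kind, $e$ vanishes by the observation, applied to the sum of the four dots around that crossing.

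Hence $e$ is the coboundary of a function $\mu\colon P\to\F$. Put
\[
z_p=\hat x_p+\mu(p)\,h\,x_p^k .
\]
The operators $z_p$ generate $R_u$, commute with all $\hat s$, and satisfy $z_p^2=\hat x_p^2$. Moreover, if $p,p'$ lie on the same circle, then
\begin{equation}\label{eq:normal}
z_p+z_{p'}=hy,\qquad\text{where $y$ has weight $k$ and coefficient sum zero.}
\end{equation}

\emph{Step 2: the case $k=0$.} By \eqref{eq:normal}, the element $z_p\in R_u$ depends only on the circle containing $p$. By Lemma~\ref{lem:square},
\[
R_u=\Lambda[z_1,\dots,z_m]/(z_i^2+chz_i).
\]
Each $\hat s$ commutes with the $z_p$, so it is determined by $\hat s(\one)$. By homogeneity, $\hat s(\one)=\one$ for a merge, and $\hat s(\one)=z_1+z_2+c'h$ with $c'\in\F$ for a split into circles $1$ and $2$. In the second case $z_1+z_2$ acts as zero on the source. Therefore
\[
0=(z_1+z_2)(z_1+z_2+c'h)=(c+c')\,h\,(z_1+z_2),
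\]
and $c'=c$. These are the formulas \eqref{eq:BN} with $ch$ in place of $h$. Sending each square-free monomial in the $x_i$ to the same monomial in the $z_i$ is thus an isomorphism from the complex with differential $d+ch\beta$ to the complex with differential $d+h\delta$. It has the form $\id+hH$, and $H$ is the required chain homotopy.

\emph{Step 3: the case $k=1$.} We adapt Shumakovitch's splitting \cite{Shu14}. Choose one marked point on each circle. By Lemma~\ref{lem:square}, $R_u=\Lambda[z_1,\dots,z_m]/(z_i^2)$. Let $\nu$ be the $\Lambda$-linear derivation of $R_u$ with $\nu(z_i)=1$. Then $\nu^2=0$, and $\nu(z_p)=1$ for every $p\in P$ by \eqref{eq:normal}.

We claim that $\nu(\hat s(\one))=0$. For a merge, $\hat s(\one)$ lies in $\Lambda$. For a split, choose $p,p'$ on the two new circles. The relation \eqref{eq:normal} on the source gives a linear form $\lambda$ in the operators $z$ such that $\lambda\,\hat s(\one)=0$, $\nu(\lambda)=0$ and $\lambda\equiv x_p+x_{p'}\pmod h$. Applying $\nu$ gives $\lambda\,\nu(\hat s(\one))=0$. Now $\nu(\hat s(\one))$ lies in $\Lambda$, and $\lambda$ is nonzero modulo $h$ in the free $\Lambda$-module $R_v$. This proves the claim.

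It follows that $\nu$ commutes with $d+h\delta$. For a fixed $p$ we have $\nu z_p+z_p\nu=1$. So the deformed complex is the direct sum of the isomorphic subcomplexes $\ker\nu$ and $z_p\ker\nu$. Each is free over $\Lambda$, and each is isomorphic modulo $h$ to the reduced Khovanov complex. The map induced by $\delta$ is the Bockstein of the sequence $\F\to\Lambda\to\F$. It is therefore a sum of two copies of an operation of bidegree $(1,0)$ on reduced homology. Such an operation vanishes if the reduced homology is thin.
\end{proof}

\subsection{The constant and the completion of the proofs}
Suppose that the reduced homology of $L$ over $\F$ is thin. Then the mod $2$ cohomology of each $\X^j(L)$ lies in two adjacent degrees. So $\Sq^2=0$, and functional squares of self-maps are defined on all classes, with no indeterminacy. This applies to all alternating knots \cite{MO08}.

\begin{proof}[Proof of Theorem~\ref{thm:turner}]
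By Lemma~\ref{lem:functional} and Proposition~\ref{prop:identify}, the theorem holds with $c\beta$ in place of $\beta$. It remains to show that $c=1$.

Suppose that $c=0$. Let $D$ be the mirror of the diagram $K$ in Theorem~\ref{thm:trefoil}, so that $\Y(D)=\X(K)$. Let $J$ be the set of self-maps $f$ of $\X(K)$, not necessarily preserving the quantum grading, which vanish on rational and mod $2$ cohomology and satisfy $\Sq^2_f=0$. By naturality and additivity, $J$ is a two-sided ideal. Lemma~\ref{lem:functional} and Proposition~\ref{prop:identify} show that $b\in J$ and $a-\id\in J$. Lemmas~\ref{lem:isotopy} and~\ref{lem:tube} then give
\[
\X(\rho)\equiv\pm\id\pmod J.
\]
This contradicts Theorem~\ref{thm:trefoil}. Indeed, $\X(\rho)+\id$ is nonzero on the rational cohomology of $\X^1(K)$. The map $\X(\rho)-\id$ restricts to $-2\cdot\id$ on the Moore spectrum $\X^7(K)$, and $\Sq^2$ is nonzero on the cone of this map.
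\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alt}]
The reduced homology of $L$ over $\F$ is thin, of rank $\det L>1$. The reduced Bar-Natan spectral sequence converges to a group of rank one, and its $r$-th differential has bidegree $(1,2r)$ \cite{Tur06}. By thinness only the first differential can be nonzero. So $\beta$ is nonzero on reduced homology, which we view as the homology of $\CKh/x_p\CKh$.

Multiplication by $x_p$ factors as
\[
\CKh\longrightarrow\CKh/x_p\CKh\cong x_p\CKh\longrightarrow\CKh.
\]
On mod $2$ homology the first map is surjective and the last is injective \cite{Shu14}. Hence $x_p\beta\ne0$ on $\Kh(L;\F)$. In particular $\beta\neq0$, and $\X(S_L)$ is essential by Theorem~\ref{thm:turner}.

In the sweep-around movie, an arc of $L$ passes over the rest of the diagram and returns under it. Its surface is $L\times I$ tubed to the enclosing sphere. By Theorem~\ref{thm:LLS}(d), its map is $a\pm x_pb$ up to an overall sign. This is the identity on rational cohomology, so it is not $-\id$. By Lemma~\ref{lem:functional}, Proposition~\ref{prop:identify} and Theorem~\ref{thm:turner}, the functional square of $a\pm x_pb-\id$ is $x_p\beta\ne0$. So it is not $\id$ either.
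\end{proof}

\end{document}
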